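\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm,url}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}

\title{Integer distance sets and Stepanov's method in two variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{52C10, 11D45, 11N36, 11T06}
\keywords{Integer distance sets, Stepanov's method, larger sieve}

\begin{document}

\begin{abstract}
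Greenfeld, Iliopoulou, and Peluse recently showed that a planar set of diameter at most $N$, all of whose distances are integers, either has $(\log N)^{O(1)}$ points or lies almost entirely on a line or a circle. We prove that the exponent can be taken to be $1+o(1)$: if $N$ is large and the set has at least $(\log N)^{1+\epsilon}$ points, then all but $4\log\log N$ of them lie on one line or circle. In particular, $n$ points with integer distances, no three collinear and no four concyclic, have diameter at least $\exp(n^{1-o(1)})$. The proof is unconditional and effective. It combines a two-dimensional larger sieve with a bound beyond the square-root barrier for sets with square distances modulo a prime.
\end{abstract}

\maketitle

\section{Introduction}
In this paper, $p$ is an odd prime, $d=(p-1)/2$, and $\F$ is an algebraic closure of the field $\F_p$. We identify the Euclidean plane with $\CC$.

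A set $S\subset\CC$ is an \emph{integer distance set} if $|z-z'|\in\Z$ for all $z,z'\in S$. It is in \emph{general position} if no three of its points are collinear and no four are concyclic. Anning and Erd\H{o}s \cite{AE45} proved that infinite integer distance sets are collinear. Finite ones can be large without being collinear: Harborth, Kemnitz, and M\"oller \cite{HKM93} constructed examples with $n$ points and diameter $n^{O(\log\log n)}$. However, all known large examples lie almost entirely on a line or a circle, and the largest known example in general position has seven points \cite{KK08}. Erd\H{o}s repeatedly asked how large such a set can be; see \cite{GIP} for the history. We consider the quantitative form of his problem.

\begin{question}\label{q1}
How many points can an integer distance set in general position have, if its diameter is at most $N$?
\end{question}

Any answer to the following structural question gives an upper bound in Question~\ref{q1}.

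\begin{question}\label{q2}
How many points force an integer distance set of diameter at most $N$ to lie almost entirely on one line or circle?
\end{question}

For a long time the best bound in Question~\ref{q1} was $O(N)$, which follows from the work of Solymosi \cite{S03}. Greenfeld, Iliopoulou, and Peluse \cite[Theorem 1.1]{GIP} made a breakthrough by counting rational points on varieties of polylogarithmic degree. They showed that either $|S|\ll(\log N)^{O(1)}$, with an unspecified exponent, or all but $O((\log\log N)^2)$ points of $S$ lie on a line or a circle. Under Lang's conjecture, Ascher, Braune, and Turchet \cite{ABT20} obtained a bound in Question~\ref{q1} that is independent of $N$, although not explicit. As reported in \cite{S26}, a proof of the Bombieri--Lang conjecture has recently been announced by OpenAI but has not been refereed. We make no use of it. Our aim is an effective bound, and we do not obtain one independent of $N$.

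We approach both questions through their finite field model. Modulo $p$, an integer distance set becomes a subset of $\F_p^2$ on whose differences a binary quadratic form takes only square values. Character sums bound the size of such a set by $O(p)$, the square root of the size of the plane, and lines attain this bound. The same barrier appears in one dimension, for cliques in Paley graphs. There Hanson and Petridis \cite{HP21} improved the constant by Stepanov's method, and very recently Cochrane \cite{C26} lowered the exponent from $1/2$ to $2/5$. We need a result of this kind in the plane, and it has to be sensitive to the degree of a curve containing the set.

\textbf{Notation.} We write $X\ll Y$ or $Y\gg X$ to mean $X=O(Y)$. The \emph{bidegree} of a nonzero polynomial in two variables, or of the curve it defines, is the pair of its partial degrees. Curves may be reducible. The space of polynomials whose partial degrees are less than $s$ and $t$ is denoted by $\cP(s,t)$. We use B\'ezout's theorem in the following form: curves of bidegrees $(s,t)$ and $(s',t')$ with no common component meet in at most $st'+s't$ points, counted with multiplicity. Finally, $(y)_i=y(y-1)\cdots(y-i+1)$.

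\textbf{Structure of the paper.}
Section~\ref{sec:results} contains the statements of our theorems and describes the earlier ideas that they use. Section~\ref{sec:prelim} collects lemmas on planar sets and on multiplicities of polynomials. The proofs are in Section~\ref{sec:proof}. Theorem~\ref{thm:ff} occupies Sections~\ref{subsec:upper}--\ref{subsec:ff}, curves of bounded degree are treated in Section~\ref{subsec:weil}, and Theorem~\ref{thm:main} is deduced in Section~\ref{subsec:finish}.

\section{New results}\label{sec:results}
Our main result shows that the exponent in the theorem of Greenfeld, Iliopoulou, and Peluse can be taken arbitrarily close to $1$.

\begin{thm}\label{thm:main}
For each $\epsilon>0$ there is an effectively computable $N_0$ with the following property. Let $N\geq N_0$, and let $S$ be an integer distance set of diameter at most $N$. If $|S|\geq(\log N)^{1+\epsilon}$, then there is a line or a circle containing all but at most $4\log\log N$ points of $S$.
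\end{thm}

This has an immediate consequence for Question~\ref{q1}.

\begin{cor}
An integer distance set in general position of diameter at most $N$ has at most $(\log N)^{1+o(1)}$ points as $N\to\infty$. Equivalently, such a set with $n$ points has diameter at least $\exp(n^{1-o(1)})$.
\end{cor}

We now state the finite field result behind Theorem~\ref{thm:main}. Call a finite set $X\subset\F^2$ a \emph{clique} if
$$
\big((a_1-b_1)(a_2-b_2)\big)^d\in\{0,1\}\qquad\text{for all }(a_1,a_2),(b_1,b_2)\in X.
$$
The two coordinates play the roles of $z$ and $\bar z$. For integers $1\leq D\leq\nu$, we say that $X$ is \emph{$(\nu,D)$-regular} if the following conditions hold.
\begin{itemize}
\item[(R1)] $|X|\geq\nu D/2$.
\item[(R2)] $X$ lies on a curve of bidegree at most $(4D,4D)$.
\item[(R3)] For all $s,t\geq0$, a nonzero polynomial of bidegree at most $(s,t)$ vanishes at no more than $\min\{sD+t\nu,\ s\nu+tD\}$ points of $X$.
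\end{itemize}
Such a set behaves like $\nu D$ typical points on a curve of degree about $D$. Both definitions are symmetric in the two coordinates.

\begin{thm}\label{thm:ff}
For each $\eta>0$ there is an effectively computable $D_\eta$ with the following property. Suppose that $D\geq D_\eta$, that $\nu D\leq p^{3/4}$, and that $\F^2$ contains a $(\nu,D)$-regular clique. Then
$$
\nu^2D<p^{1+\eta}.
$$
\end{thm}

Some lower bound on $D$ is necessary, since any $\nu$ points of the line $\{(x,x):x\in\F_p\}$ form a $(\nu,1)$-regular clique. The dependence on $D$ is what the application requires. From an integer distance set with $n$ points, our sieve produces a $(\nu,D)$-regular clique with $\nu D\gg n/\log n$, modulo a prime of size about $\nu\log N$. We have no control on the ratio $\nu/D$, but Theorem~\ref{thm:ff} gives the same bound on $n$ whatever this ratio is.

The proof of Theorem~\ref{thm:ff} builds on the work of Hanson and Petridis \cite{HP21} and of Cochrane \cite{C26}. From the former we take the observation that, on a clique, the derivatives of a high power agree with polynomials of low degree. From the latter we take three ideas: multiplying a product of such powers by monomials and saving dimensions through a differential identity, turning one linear relation into relations of low degree, and expanding a relation at a singular point. Cochrane works with two factors in one variable. Our main new ingredient is a rank estimate, Proposition~\ref{prop:lower}, for many factors in two variables.

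The sieve is a determinantal form of Gallagher's larger sieve \cite{G71}, in the spirit of Helfgott and Venkatesh \cite{HV09}. In one dimension, the larger sieve was combined with bounds from Stepanov's method by Kim, Yip, and Yoo \cite{KYY} and by Yip \cite{Y23} in their work on Diophantine tuples.

\section{Preliminaries}\label{sec:prelim}
This section contains the geometric tools for the proof. None of them involves the clique condition.

\subsection{Planar sets}
The next lemma goes back to Kemnitz. It follows from \cite[Lemma 2.1]{GIP} after dilating by an integer not exceeding $2N$.

\begin{lem}\label{lem:lattice}
A non-collinear integer distance set of diameter at most $N$ is similar to an integer distance set contained in $\{z\in\Z[\sqrt{-u}]:|z|\leq2N^2\}$, for some positive integer $u\leq4N^4$.
\end{lem}

We also need to find, inside an arbitrary planar set, a large subset of a definite shape.

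\begin{lem}\label{lem:shape}
Let $S\subset\CC$ have $n\geq4$ elements. Then there are integers $1\leq D\leq\nu$ with $\nu D\geq n/(8\log_2n)$, and a subset $S_0\subset S$ of size $\nu D$, such that the points $(z,\bar z)$ with $z\in S_0$ lie on a curve of bidegree at most $(4D,4D)$, and the square matrix
\begin{equation}\label{eq:matrix}
\big(z^i\bar z^j\big)_{z\in S_0,\ 0\leq i<\nu,\ 0\leq j<D}
\end{equation}
is invertible.
\end{lem}
\begin{proof}
Identify $z$ with $(z,\bar z)\in\CC^2$. It suffices to find $\nu$, $D$, and a subset of $S$ that lies on a curve of bidegree at most $(4D,4D)$ and on which no nonzero element of $\cP(\nu,D)$ vanishes identically.

As long as some irreducible curve, of bidegree $(s,t)$ say, contains more than $(s+t)\sqrt n$ of the remaining points, remove those points. Suppose first that at least $n/2$ points survive. A curve containing all of them has $s+t\geq\sqrt n/2$. By counting coefficients, they do lie on a curve of bidegree at most $(\sqrt n,\sqrt n)$. So we may take $\nu=D=\lceil\sqrt n/4\rceil$.

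Otherwise, let $C_i$ be the curves used, let $(s_i,t_i)$ be their bidegrees, and let $n_i$ be the number of points removed with $C_i$. Since $(s_i+t_i)\sqrt n<n_i\leq n$, we have $n_i>(s_i+t_i)^2$. The image of $C_i$ under $(z,w)\mapsto(\bar w,\bar z)$ has bidegree $(t_i,s_i)$ and contains the same $n_i$ points. By B\'ezout's theorem it equals $C_i$, so $s_i=t_i$.

Choose a power of two $\nu$ such that the curves with $\nu\leq n_i/(2t_i)<2\nu$ account for at least $n/(2\log_2n)$ points. Keep only these curves and points, and put $D=\sum t_i$. Then $4\nu D\geq n/(2\log_2n)$ and $D<\sqrt n/2<\nu$. A polynomial in $\cP(\nu,D)$ vanishing at these points has at least $2\nu t_i$ zeros on $C_i$, so it vanishes on $C_i$ by B\'ezout's theorem. The union of the $C_i$ has bidegree $(D,D)$, so the polynomial is zero.
\end{proof}

\subsection{Multiplicities on regular sets}
The following zero estimate is proved by a standard differentiation argument; compare \cite{P86}. We write $\partial_l=\partial/\partial x_l$.

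\begin{lem}\label{lem:jets}
Let $X$ be $(\nu,D)$-regular with $\nu<p$. Let $E\geq1$, put $M_1=\lceil8E/\nu\rceil$ and $M_2=\lceil8E/D\rceil$, and assume that $2M_2\leq p$. If $F\in\F[x_1,x_2]$ has partial degrees at most $E$ and
$$
\partial_1^i\partial_2^jF(b)=0\qquad(b\in X,\ i<2M_1,\ j<2M_2),
$$
then $F=0$.
\end{lem}
\begin{proof}
Suppose that $F\neq0$. The derivatives $\partial_1^i\partial_2^jF$ with $i\leq M_1$ and $j\leq M_2$ lie in the ideal $((x_1-b_1)^{M_1},(x_2-b_2)^{M_2})$ for every $b\in X$. Let $G$ be their greatest common divisor. After dividing them by $G$, we can find two coprime linear combinations. These have intersection multiplicity at least $M_1M_2$ at each $b\in X$ with $G(b)\neq0$. Hence there are at most $2E^2/(M_1M_2)\leq\nu D/32$ such points.

Let $G_1$ be an irreducible factor of $G$, and let $k$ be its multiplicity in $F$. If $\partial_lG_1\neq0$, then $k>M_l$. Indeed, otherwise $k<p$ and
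$$
\partial_l^kF\equiv k!\,(\partial_lG_1)^k\,F/G_1^k\not\equiv0\pmod{G_1}.
$$
An irreducible polynomial over $\F$ has a nonzero partial derivative, so $k>M_1$ in every case. Thus the partial degrees of $G_1$ are at most $\nu/8<p$, and therefore $k>M_2$ whenever $G_1$ involves $x_2$. It follows that the product of the distinct irreducible factors of $G$ has bidegree at most $(\nu/8,D/8)$. By (R3), it vanishes at no more than $\nu D/4$ points of $X$. The two counts contradict (R1).
\end{proof}

For the second estimate we use heights. Let $L$ be a function field in one variable over an algebraically closed field of characteristic $p$. For nonzero $P\in L[x]$ and a place $v$, let $v(P)$ be the least valuation of a coefficient, and put $H(P)=-\sum_vv(P)$. The height $H$ is nonnegative, and it is additive by Gauss's lemma. For $\zeta\in L$, put $H(\zeta)=H(x-\zeta)$; this is the number of poles of $\zeta$.

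\begin{lem}\label{lem:height}
Let $P\in L[x]$ be nonzero of degree less than $T\leq p$, and let $\zeta\in L$ be a root of multiplicity $e\geq0$. For each place $v$ at which $\zeta$ is regular, scale $P$ so that $v(P)=0$, and let $o_v\geq e$ be the multiplicity of $\zeta(v)$ as a root of the reduction of $P$. Then
$$
\sum_v(o_v-e)\leq T\big(2H(P)+H(\zeta)\big).
$$
\end{lem}
\begin{proof}
By factoring, it suffices to prove that $\sum_vo_v\leq k(2H(P)+H(\zeta))$ when $P$ is irreducible of degree $k<p$ and $P(\zeta)\neq0$.

The integers $v(P(\zeta))-v(P)$ sum to $H(P)$. Each is at least $k\min\{0,v(\zeta)\}$, and it is positive if $o_v\geq1$. So at most $H(P)+kH(\zeta)$ places have $o_v\geq1$.

The resultant $R$ of $P$ and $P'$ is nonzero. The integers $v(R)-(2k-1)v(P)$ are nonnegative and sum to $(2k-1)H(P)$. After scaling, the Sylvester matrix has corank at least $o_v-1$ modulo $v$, so $o_v-1\leq v(R)-(2k-1)v(P)$. Adding the two bounds proves the lemma.
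\end{proof}

\begin{cor}\label{cor:contact}
Let $X$ be $(\nu,D)$-regular with $4D<p$. Let $D_0\leq I\leq m/4$ and $T\leq p$, where $D_0,I,m,T$ are positive integers. Let $P\in\F[x,z,w]$ be nonzero, with degrees less than $T$, $I$, $D_0$ in $x$, $z$, $w$ respectively. Then
$$
\#\{a\in X:(x-a_1)^m\mid P(x,a_1,a_2)\}\leq ID+2D_0\nu+\frac{60TID}{m}.
$$
\end{cor}
\begin{proof}
By (R3), at most $ID+D_0\nu$ points $a$ satisfy $P(x,a_1,a_2)=0$ identically. Discard them. Every other point lies on an irreducible component $C$ of the curve in (R2) such that $P$ is nonzero in $\F(C)[x]$. Let $e_C$ be the multiplicity of $z$ as a root of $P$ in $\F(C)[x]$.

If $C$ has bidegree $(s,t)$, then $H(z)+H(w)=s+t$ and $H(P)\leq I(s+t)$ over $\F(C)$. When $e_C\leq m/2$, Lemma~\ref{lem:height} shows that $C$ contains at most $6TI(s+t)/m$ of the remaining points that we are counting. These components contribute at most $48TID/m$ in total.

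Let $g_1(z,w)$ be the product of the equations of the components with $e_C>m/2$. Write $P=(x-z)^eP_1$ with $P_1(z,z,w)\neq0$. Then $e<I\leq m/4$, so $g_1$ divides $P_1(z,z,w)$, and $\deg_wg_1<D_0$. Next, regard $P$ as a polynomial over $k(z)$, where $k$ is an algebraic closure of $\F(w)$. Here $H(P)\leq I$ and $H(z)=1$. Since $g_1$ is squarefree and $\deg_zg_1<p$, it has $\deg_zg_1$ distinct roots in $k$, and $o_v>m/2$ at each of them. Lemma~\ref{lem:height} gives $\deg_zg_1\leq12TI/m$. By (R3), at most $12TID/m+D_0\nu$ points of $X$ are zeros of $g_1$.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}
We begin with Theorem~\ref{thm:ff}. It is enough to take $0<\eta\leq1/20$ and to prove the bound with $2\eta$ in place of $\eta$. In Sections~\ref{subsec:upper}--\ref{subsec:ff}, we therefore assume that $X$ is a $(\nu,D)$-regular clique with
\begin{equation}\label{eq:assume}
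\nu D\leq p^{3/4},\qquad\nu^2D\geq p^{1+2\eta},
\end{equation}
where $D$, and hence $\nu$ and $p$, are sufficiently large in terms of $\eta$. Implied constants in these sections depend only on $\eta$. Put
$$
r_0=\lceil4/\eta\rceil+2,\qquad c=\frac1{300r_0^3},\qquad\Lambda=8r_0+8,
$$
$$
I=\big\lfloor\min\{p/\nu,\ \nu p^{-\eta}\}\big\rfloor,\qquad\delta=\min\{I,D\},\qquad D_0=\lceil c\delta\rceil,
$$
$$
M_1=\lceil8r_0p/\nu\rceil,\qquad M_2=\lceil8r_0p/D\rceil,\qquad\gamma=d+2M_2.
$$
By \eqref{eq:assume}, we have $\nu\geq p^{1/3}$ and $p/\nu\geq p^{1/4}D$. It follows that
\begin{equation}\label{eq:params}
p^{1/4}\leq I\leq M_1\leq M_2\leq p/16,\qquad I\leq c\nu,\qquad D_0\leq2c\delta,\qquad I\delta\geq p^{1/5}D.
\end{equation}

We choose subsets $X_1,\ldots,X_{r_0}$ of $X$ with
\begin{equation}\label{eq:parts}
|X_k|\geq\frac{\nu D}{4r_0^2},
\end{equation}
such that points of different subsets have different first coordinates and different second coordinates. To do so, color the first coordinates and the second coordinates independently at random with $r_0$ colors, and let $X_k$ consist of the points with both coordinates of color $k$. By (R3), a horizontal or vertical line contains at most $D$ points of $X$. So $|X_k|$ has mean $|X|/r_0^2$ and variance at most $2D|X|$, and Chebyshev's inequality gives \eqref{eq:parts} for all $k$ with positive probability.

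For $0\leq r\leq r_0$, let $\Omega_r=X_1\times\cdots\times X_r$, with coordinates $(z_1,w_1),\ldots,(z_r,w_r)$. Define
$$
\Pi_1=\prod_{k=1}^r(x_1-z_k),\qquad\Pi_2=\prod_{k=1}^r(x_2-w_k),\qquad\Pi=\Pi_1\Pi_2,\qquad\Phi=\Pi^\gamma.
$$
We view these as functions on $\Omega_r$ with values in $\F(x)=\F(x_1,x_2)$. Let $U(s)$ be the set of monomials in $z_1,w_1,\ldots,z_r,w_r$ with every exponent less than $s$. The proof compares two estimates for the rank of the functions $\mu\,\partial_1^i\partial_2^j\Phi$, where $\mu$ is such a monomial.

\subsection{Bounding the rank from above}\label{subsec:upper}
The following proposition extends the dimension count in \cite[Section 3.2]{C26}. The factor $I^{-2}$ is the saving over the trivial bound.

\begin{prop}\label{prop:upper}
Let $2\leq r\leq r_0$ and $J_1,J_2\geq I$. The functions $\mu\,\partial_1^i\partial_2^j\Phi$ on $\Omega_r$, with $\mu\in U(2I)$, $i<J_1$, and $j<J_2$, span a space of dimension $\ll(I\delta)^rJ_1J_2/I^2$ over $\F(x)$.
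\end{prop}
\begin{proof}
Let $V$ be the space of functions on $X$ given by polynomials in $\cP(2I,2I)$, in variables $z,w$ and with coefficients in $\F(x)$. Let $V_1$ and $V_2$ be the images in $V$ of $(x_1-z)\cP(2I-1,2I)$ and $(x_2-w)\cP(2I,2I-1)$. We claim that
$$
\dim V\ll I\delta,\qquad\dim V/V_l\ll\delta\quad(l=1,2),\qquad\dim V/(V_1+V_2)\ll\delta/I.
$$
If $I\leq2D$, this follows from the trivial bounds $4I^2$, $2I$, and $1$. If $I>2D$, then the equation $g$ of the curve in (R2) lies in $\cP(2I,2I)$, and its multiples vanish on $X$. Thus $\dim V\leq16ID$. Setting $z=x_1$ and reducing modulo $g(x_1,w)$ gives $\dim V/V_1\leq4D$, and likewise for $V_2$. Moreover $V_1+V_2=V$, because $g(x_1,x_2)\neq0$. This proves the claim.

Choose a basis of $V$ containing bases of both $V_1$ and $V_2$. Counting tensors of basis elements, we see that $V_1^{\otimes r}$ and $V_2^{\otimes r}$ have codimension $\ll(I\delta)^r/I$ in $V^{\otimes r}$, and that their sum has codimension $\ll(I\delta)^r/I^2$.

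We have $\Pi_1\partial_1\Phi=\gamma(\partial_1\Pi_1)\Phi$. Differentiating this identity shows that, for $i\geq1$, the function $\Pi_1\partial_1^i\partial_2^j\Phi$ is a linear combination of the functions $(\partial_1^{i-i'}\Pi_1)\,\partial_1^{i'}\partial_2^j\Phi$ with $i'<i$. Every derivative of $\Pi_1$ has degree at most $1$ in each $z_k$. Hence, as functions on $\Omega_r$,
$$
V_1^{\otimes r}\cdot\partial_1^i\partial_2^j\Phi\ \subset\ \sum_{i'<i}V^{\otimes r}\cdot\partial_1^{i'}\partial_2^j\Phi\qquad(i\geq1),
$$
and similarly for $V_2$ when $j\geq1$. Now add the spaces $V^{\otimes r}\cdot\partial_1^i\partial_2^j\Phi$ in order of increasing $i+j$. The total dimension is $\ll(I\delta)^r(1+J_1/I)(1+J_2/I)$.
\end{proof}

\subsection{Bounding the rank from below}
We show that, for a suitable $r$, the bound of Proposition~\ref{prop:upper} is attained up to a constant even when $J_1$ and $J_2$ are comparable to $p$.

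\begin{prop}\label{prop:lower}
There is an $r$ with $2\leq r\leq r_0$ such that the functions $\mu\,\partial_1^i\partial_2^j\Phi$ on $\Omega_r$, with $\mu\in U(I)$ and $i,j\geq0$, span a space of dimension $\gg(I\delta)^rp^2/I^2$ over $\F(x)$.
\end{prop}

The proof adds one factor to $\Phi$ at a time. A \emph{box of length $r$} is a tuple of positive integers
$$
\cB=(J_1,J_2;s_1,t_1,\ldots,s_r,t_r).
$$
We write $|\cB|$ for the product of its entries, and $\cB/\Lambda$ for the box in which every entry $s$ is replaced by $\lceil s/\Lambda\rceil$. The \emph{monomials of $\cB$} are the $|\cB|$ formal operators
$$
z_1^{\alpha_1}w_1^{\beta_1}\cdots z_r^{\alpha_r}w_r^{\beta_r}\,\partial_1^i\partial_2^j\qquad(\alpha_k<s_k,\ \beta_k<t_k,\ i<J_1,\ j<J_2).
$$
A \emph{relation in $\cB$} is an $\F(x)$-linear combination of these monomials that annihilates $\Phi$ at every point of $\Omega_r$. We call $\cB$ \emph{free} if its only relation is zero. Put $K=\F(x_2)$.

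Our first lemma adapts the argument of \cite[Sections 3.4--3.5]{C26}.

\begin{lem}\label{lem:amplify}
Let $\cB$ be a box of length $r\leq r_0$, and put $T=r_0J_1$. If $\cB/\Lambda$ is not free, then the relations in $\cB$ whose coefficients lie in $K[x_1]$ and have degree less than $T$ form a $K$-space of dimension at least $T|\cB|/2$.
\end{lem}
\begin{proof}
Take a nonzero relation in $\cB/\Lambda$ and multiply it on the left by monomials. At least $(1-1/\Lambda)^{2r+2}|\cB|\geq3|\cB|/4$ of the products lie in $\cB$. They are relations, and they are linearly independent because their leading monomials are distinct. So the linear system defining the relations in $\cB$, which has one equation for each point of $\Omega_r$, has rank at most $|\cB|/4$.

Keep a basis of the equations and multiply each by $\Pi_1^{J_1}/\Phi$. The coefficients of the equations are then polynomials in $K[x_1]$ of degree at most $T$. For unknowns of degree less than $T$, each equation imposes at most $2T$ conditions over $K$. This leaves a space of dimension at least $T|\cB|-2T|\cB|/4$.
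\end{proof}

Given a box $\cB$, let $W$ be the $K$-span of those of its monomials that do not involve $\partial_1$, and put $\omega=\dim_KW$. The next lemma says that little of the freeness of $\cB$ is lost on specializing $x_1$.

\begin{lem}\label{lem:special}
Let $\cB$ be a free box of length $r$ with $J_1\geq2n$. Let $\xi\in\F$ be different from the first coordinates of all points of $X_1\cup\cdots\cup X_r$, and write $\Phi=\sum_l\Phi_l\,(x_1-\xi)^l$. Let $\kappa(\xi)$ be the dimension over $K$ of
\begin{equation}\label{eq:kernel}
\Big\{(R_0,\ldots,R_{n-1})\in W^n:\ \sum_{l<n}R_l\Phi_l=0\text{ on }\Omega_r\Big\}.
\end{equation}
Then $\sum_\xi\kappa(\xi)\leq4rn\omega$, where the sum is over all such $\xi$.
\end{lem}
\begin{proof}
At each point of $\Omega_r$, applying the $\omega$ monomials of $W$ to $\Phi$ gives a vector $f\in K[x_1]^\omega$. Since $\cB$ is free, we can choose $2n\omega$ of these vectors so that the determinant $\Delta$ with rows $(f,\partial_1f,\ldots,\partial_1^{2n-1}f)$ is nonzero. Each row is $\Pi_1^{\gamma-2n}$ times a row of polynomials of degree at most $2nr$. Hence $\sum_\xi\operatorname{ord}_\xi\Delta\leq4rn^2\omega$.

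Fix $\xi$. Choose a basis of the $K$-span of the selected vectors that is adapted to the filtration by order of vanishing at $\xi$. At most $\omega$ basis vectors have any given order, and at most $n\omega-\kappa(\xi)$ have order less than $n$. So, for $1\leq j\leq2n$, at least $(2n-j)\omega$ of them have order at least $j$, and this bound increases by $\kappa(\xi)$ when $j\geq n$. The sum of the orders is therefore at least $\omega\sum_{i<2n}i+n\kappa(\xi)$. Computing $\Delta$ in this basis, we get $\operatorname{ord}_\xi\Delta\geq n\kappa(\xi)$.
\end{proof}

We can now carry out the inductive step.

\begin{lem}\label{lem:step}
Let $\cB=(J_1,J_2;\mathbf s)$ be a free box of length $r<r_0$ with $J_1\leq cp$. Then $\cB'/\Lambda$ is free for each of the following boxes $\cB'$ of length $r+1$:
\begin{enumerate}
\item $\cB'=(J,J_2;\mathbf s,1,D_0)$, where $J=\lceil c\nu\rceil$;
\item $\cB'=(J,J_2;\mathbf s,I,D_0)$, where $m$ is an integer with $4I\leq m\leq J_1/8$, and $J$ is a positive multiple of $m$ with $J\leq\min\{cm\nu/I,\ cp\}$.
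\end{enumerate}
\end{lem}
\begin{proof}
Suppose not. Put $T=r_0J\leq p$, and let $\mathcal R$ be the space of relations in $\cB'$ given by Lemma~\ref{lem:amplify}. Below, $\Phi$, $W$, and $\omega$ refer to the box $\cB$, and $(z,w)$ are the new coordinates. An element of $\mathcal R$ of order at most $q<J$ in $\partial_1$ has the form
$$
\sum_{i\leq q}P_i(x_1,z,w)\,\partial_1^i,
$$
where each $P_i$ is a polynomial with coefficients in $W$, of degree less than $T$ in $x_1$.

Fix $a\in X_{r+1}$ and put $y=x_1-a_1$. Write $\Phi=\sum_l\Phi_ly^l$ and
$$
(x_2-a_2)^{-\gamma}\circ P_i(x_1,a_1,a_2)\circ(x_2-a_2)^\gamma=\sum_jQ_{i,j}\,y^j,\qquad Q_{i,j}\in W.
$$
The conjugation here is a $K$-linear automorphism of $W$. Our relation annihilates $y^\gamma(x_2-a_2)^\gamma\Phi$. Taking the coefficient of $y^{\gamma-q+k}$ gives, on $\Omega_r$,
\begin{equation}\label{eq:local}
\sum_{l\leq k}R_{l,k-l}\,\Phi_l=0,\qquad\text{where}\qquad R_{l,j}=\sum_{s=0}^{\min\{j,q\}}(\gamma+l)_{q-s}\,Q_{q-s,\,j-s}.
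\end{equation}
Since $d\leq\gamma\leq5p/8$, these falling factorials are nonzero modulo $p$ for $l\leq cp$.

(1) Take a nonzero relation and let $q$ be its order, so that $P_q\neq0$. The case $k=0$ of \eqref{eq:local} gives $Q_{q,0}\Phi_0=0$. We have $\Phi_0=\Pi_1(a_1)^\gamma\Pi_2^\gamma$, and $\Pi_1(a_1)$ is nowhere zero on $\Omega_r$. Hence $Q_{q,0}$ is a relation in $\cB$, and so it is zero. Thus $P_q(x_1,w)$ vanishes at $(x_1,w)=a$ for every $a\in X_{r+1}$. Take a nonzero coordinate of $P_q$ with respect to an $\F$-basis of $W$. Then (R3) gives $|X_{r+1}|\leq TD+D_0\nu\leq4r_0c\nu D$, contrary to \eqref{eq:parts}.

(2) Here $\dim\mathcal R\geq TJ\omega ID_0/2$. Filter $\mathcal R$ by order, in $J/m$ steps of length $m$. For some $q\geq m-1$, the map
\begin{equation}\label{eq:window}
\sum_{i\leq q}P_i\,\partial_1^i\ \longmapsto\ (P_q,P_{q-1},\ldots,P_{q-m+1})
\end{equation}
has rank at least $Tm\omega ID_0/2$ on the space $\mathcal R_q$ of elements of order at most $q$. We bound this rank from above.

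Apply Lemma~\ref{lem:special} with $n=4m$. For each $k<n$, equation \eqref{eq:local} says that the tuple $(R_{0,k},\ldots,R_{k,0},0,\ldots,0)$ lies in the space \eqref{eq:kernel} with $\xi=a_1$. So the linear map $\lambda_a$ sending an element of $\mathcal R_q$ to $(R_{l,j})_{l+j<n}$ has rank at most $n\kappa(a_1)$.

Consider an element in the kernel of $\lambda_a$. Let $j\leq2m-2$ and $j'=\min\{j,q\}$. For $0\leq l\leq j'$, we have
$$
0=R_{l,j}=(\gamma+l)_{q-j'}\sum_{s=0}^{j'}(\gamma+l-q+j')_{j'-s}\,Q_{q-s,\,j-s}.
$$
The coefficients in the sum are monic polynomials in $l$ of degrees $0,1,\ldots,j'$. The system is therefore of Vandermonde type, and all $Q_{q-s,j-s}$ in it vanish. In particular, $(x_1-a_1)^m$ divides $P_{q-s}(x_1,a_1,a_2)$ for every $s<m$.

By \eqref{eq:params} and \eqref{eq:parts},
$$
ID+2D_0\nu+\frac{60TID}{m}\leq65r_0c\,\nu D<|X_{r+1}|.
$$
So Corollary~\ref{cor:contact}, applied to the coordinates of the $P_{q-s}$ in an $\F$-basis of $W$, shows that an element killed by all $\lambda_a$ with $a\in X_{r+1}$ is killed by the map \eqref{eq:window}. At most $D$ points $a$ share a first coordinate. Hence
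$$
\frac{Tm\omega ID_0}2\leq\sum_{a\in X_{r+1}}n\kappa(a_1)\leq4rn^2\omega D=64rm^2\omega D.
$$
Since $T\geq rm$, this gives $cI\delta\leq ID_0\leq128D$, which contradicts \eqref{eq:params}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
The box $(1,1)$ of length $0$ is free. Lemma~\ref{lem:step}(1) gives a free box with $J_1\geq c\nu/\Lambda$. As long as $J_1<cp/(2\Lambda)$, apply Lemma~\ref{lem:step}(2) with $m=\lfloor J_1/8\rfloor$ and the largest permitted $J$. This is possible because $\nu/I\geq p^\eta$, and the new value of $J_1$ is at least
$$
\min\{p^{\eta/2}J_1,\ cp/(2\Lambda)\}.
$$
Since $J_1\geq p^{1/4}$ initially, the process stops after at most $2/\eta$ steps. At this point $J_2$ is still $1$.

Now repeat the procedure with the two coordinates interchanged, starting from the box just obtained. We reach a free box $\cB$ of length $r$, where $2\leq r\leq2+4/\eta\leq r_0$. Each step divides an entry that it retains by at most $\Lambda$. Hence $J_1,J_2\gg p$, two indices $k$ have $s_kt_k\gg\delta$, and the others have $s_kt_k\gg I\delta$. So $|\cB|\gg(I\delta)^rp^2/I^2$. All $s_k$ and $t_k$ are at most $I$, and the proposition follows.
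\end{proof}

\subsection{Cliques on curves of large degree}\label{subsec:ff}
We now use the assumption that $X$ is a clique.

\begin{proof}[Proof of Theorem~\ref{thm:ff}]
Take $r$ from Proposition~\ref{prop:lower}. Let $Y\subset\F^{\Omega_r}$ be the span of the functions $\mu\,\Phi(t)$ with $\mu\in U(I)$ and $t\in\F^2$. It contains the coefficients of $\mu\Phi$ as a polynomial in $x_1,x_2$, so
\begin{equation}\label{eq:Ylower}
\dim Y\gg(I\delta)^rp^2/I^2.
\end{equation}

For $i<2M_1$ and $j<2M_2$, put $\Psi_{ij}=\Pi^{-d}\,\partial_1^i\partial_2^j\Phi$. Since $\gamma=d+2M_2$, this is a polynomial in $x_1,x_2$ that is divisible by $\Pi$ and has partial degrees at most $2rM_2$. For $b\in X$, the clique condition says that at each point of $\Omega_r$ either $\Pi(b)=0$ or $\Pi(b)^d=1$. In both cases,
\begin{equation}\label{eq:clique}
\partial_1^i\partial_2^j\Phi(b)=\Psi_{ij}(b).
\end{equation}

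For $t\in\F^2$, let $Y(t)\subset\F^{\Omega_r}$ be the span of the functions
$$
\mu\,\partial_1^k\partial_2^l\Psi_{ij}(t)\qquad(\mu\in U(I),\ k,l<I,\ i<2M_1,\ j<2M_2).
$$
Its dimension is at most the rank of the same family over $\F(x)$, before $x$ is specialized to $t$. For $k,l<I$, the function $\Pi^{d+I}\partial_1^k\partial_2^l(\Pi^{-d})$ is a polynomial of degree at most $I$ in each coordinate of $\Omega_r$. By Leibniz's rule, multiplication by $\Pi^{d+I}$ therefore maps the family into the space of Proposition~\ref{prop:upper} with $J_1=3M_1$ and $J_2=3M_2$. Thus
\begin{equation}\label{eq:Yt}
\dim Y(t)\ll(I\delta)^r\frac{M_1M_2}{I^2}\ll(I\delta)^r\frac{p^2}{\nu DI^2}.
\end{equation}

On each irreducible component of the curve in (R2), of bidegree $(s_1,s_2)$ say, choose $\lfloor2rM_2(s_1+s_2)/I\rfloor+1$ points. Let $\mathcal T$ be the set of all these points, so that $|\mathcal T|\ll DM_2/I\ll p/I$. We claim that $Y\subset\sum_{t\in\mathcal T}Y(t)$.

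Let $\lambda$ be a linear functional on $\F^{\Omega_r}$ vanishing on this sum, and let $\mu\in U(I)$. Each polynomial $\lambda(\mu\Psi_{ij})$ has multiplicity at least $I$ at every point of $\mathcal T$. By B\'ezout's theorem it vanishes on every component of the curve, and hence on $X$. By \eqref{eq:clique}, the polynomial $\lambda(\mu\Phi)$ satisfies the hypotheses of Lemma~\ref{lem:jets} with $E=r_0p$. So it is zero, which proves the claim.

Comparing \eqref{eq:Ylower} with \eqref{eq:Yt}, we obtain $\nu D\ll|\mathcal T|\ll p/I$. By the definition of $I$, either $D\ll1$ or $\nu^2D\ll p^{1+\eta}$. Both are impossible when $D$ is large, the second because of \eqref{eq:assume}.
\end{proof}

\subsection{Cliques on curves of bounded degree}\label{subsec:weil}
For the remaining values of $D$ we use Weil's bound, in the form given by Perel'muter \cite{P69}. Let $\chi$ be the quadratic character of $\F_p$, and let $C$ be a smooth, projective, absolutely irreducible curve of genus $g$ over $\F_p$. Then $|C(\F_p)|\leq p+1+2g\sqrt p$. Moreover, if $f\in\F_p(C)$ is not a square in $\F(C)$, then the sum of $\chi(f(P))$ over the rational points $P$ that are not poles of $f$ is $O((g+\deg f)\sqrt p)$.

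For $\theta\in\F^*$ with $\theta^2\in\F_p$, put $\mathcal E_\theta=\{(x+\theta y,x-\theta y):x,y\in\F_p\}$.

\begin{prop}\label{prop:weil}
For each $k_0\geq1$ there is a constant $C_0$ with the following property. Let $A,B\subset\mathcal E_\theta$ be such that $A\cup B$ is a clique and $B$ lies on a curve of bidegree at most $(k_0,k_0)$. Suppose that both coordinate functions are injective on $A$, and that every curve of bidegree at most $(1,1)$ misses at least $\log_2p+C_0$ points of $A$. Then $|B|\leq C_0\sqrt p\log p$.
\end{prop}
\begin{proof}
Implied constants depend on $k_0$, and we may assume that $p$ is large. It suffices to bound $|B\cap C|$ for an irreducible component $C$ of the given curve. In the coordinates $x,y$, the points of $B$ are $\F_p$-rational. If $C$ is not defined over $\F_p$ in these coordinates, then $B\cap C$ also lies on a conjugate of $C$, and $|B\cap C|\ll1$. So assume that $C$ is defined over $\F_p$.

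Write $z=x+\theta y$ and $w=x-\theta y$, and let $(s,t)$ be the bidegree of $C$ in $z,w$. By symmetry we may assume that $t\geq s$. For all but $O(1)$ values $\xi$, the line $z=\xi$ meets $C$ transversally in $t$ distinct points. Remove from $A$ the $O(1)$ points whose first coordinate is exceptional. If $t=1$, remove also the points lying on $C$. For large $C_0$, at least $2k$ points remain, where $k=\lceil\frac12\log_2p\rceil$.

For each remaining point $a$, there is a point $P_a\neq a$ of $C$ on the line $z=a_1$. The function $f_a=(z-a_1)(w-a_2)\in\F_p(C)$ has a simple zero at $P_a$, and at most one other $f_{a'}$ vanishes there. We can thus choose greedily $k$ of these functions, $f_1,\ldots,f_k$, such that each has a simple zero at a point where the later ones are finite and nonzero. No nonempty product of them is a square in $\F(C)$. Expanding the product and applying Weil's bound, we find that
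$$
\sum_P\prod_{i=1}^k\big(1+\chi(f_i(P))\big)\leq p+O(2^kk\sqrt p),
$$
where $P$ runs over the smooth affine rational points of $C$. All terms are nonnegative, and all but $O(k)$ points of $B\cap C$ contribute $2^k$. Hence $|B\cap C|\ll\sqrt p\log p$.
\end{proof}

\subsection{Finishing the proof}\label{subsec:finish}
It remains to find a small prime modulo which the set from Lemma~\ref{lem:shape} keeps its shape.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\epsilon\leq1/10$. Put $h=\log N$, $n=\lceil h^{1+\epsilon}\rceil$, and $\ell=\lceil4\log h\rceil$, with $N$ large in terms of $\epsilon$. Suppose that $|S|\geq n$ and that every line or circle misses at least $\ell$ points of $S$. By Lemma~\ref{lem:lattice}, we may assume that $S\subset\mathcal O=\Z[\sqrt{-u}]$, where $u\leq4N^4$, and that $|z|\leq2N^2$ for all $z\in S$.

We first choose a set $A\subset S$ of size $2\ell+2$ such that every line or circle misses at least $\ell$ points of $A$. Take any $2\ell+2$ points of $S$. If they do not work, then some line or circle contains at least $\ell+2$ points of $S$. In that case take $\ell+2$ points on it and $\ell$ points off it.

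Four points are collinear or concyclic exactly when the determinant with rows $(1,z,\bar z,z\bar z)$ vanishes. Let $G$ be the product of $2u$, the squared distances between distinct points of $A$, and the squared moduli of all nonzero determinants of this form with points in $A$. Then $G$ is a positive integer, and $\log G\ll\ell^4h$.

Apply Lemma~\ref{lem:shape} to $n$ points of $S$, obtaining $\nu$, $D$, and $S_0$. Then
\begin{equation}\label{eq:size}
\frac n{8\log_2n}\leq\nu D\leq n,\qquad\nu\geq h^{1/2}.
\end{equation}
Let $\Delta\in\mathcal O$ be the determinant of the matrix \eqref{eq:matrix}. Hadamard's inequality gives
$$
\log|\Delta|^2\leq\nu D\big(\log(\nu D)+4\nu\log(2N^2)\big)\leq10\nu^2Dh.
$$
So the primes dividing $|\Delta|^2$ with exponent greater than $\nu D/4$ satisfy $\sum\log p\leq40\nu h$. Also $\log G=o(\nu h)$. By the prime number theorem, there is a prime
$$
50\nu h\leq p\leq100\nu h
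$$
such that $p\nmid G$ and the exponent of $p$ in $|\Delta|^2$ is at most $\nu D/4$. By \eqref{eq:size}, we have $h^{3/2}\leq p\leq h^{11/5}$ and $\nu D\leq p^{3/4}$.

Fix a ring homomorphism $\pi:\mathcal O\to\F$, put $\theta=\pi(\sqrt{-u})$, and define $\rho(z)=(\pi(z),\pi(\bar z))\in\mathcal E_\theta$. Since $(z-z')(\bar z-\bar z')$ is the square of an integer for $z,z'\in S$, the set $\rho(S)$ is a clique.

The matrix \eqref{eq:matrix} and its complex conjugate act on $\mathcal O^{\nu D}$ with cokernels of order $|\Delta|^2$. Hence their images under $\pi$ have corank at most $\nu D/4$. Choose a maximal independent set of rows in each image, and intersect the two corresponding subsets of $S_0$. This gives a set $X\subset\rho(S_0)$ of at least $\nu D/2$ points that imposes independent conditions on both $\cP(\nu,D)$ and $\cP(D,\nu)$.

We check that $X$ is $(\nu,D)$-regular. Condition (R1) is clear. Condition (R2) holds because a linear dependence among the columns of a matrix over $\mathcal O$ persists after applying $\pi$. For (R3), let $F\neq0$ have bidegree $(s,t)$ and vanish on $X'\subset X$. If $s<\nu$ and $t<D$, then all elements of $F\cdot\cP(\nu-s,D-t)$ vanish on $X'$, so
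$$
|X'|\leq\nu D-(\nu-s)(D-t)\leq sD+t\nu.
$$
For other $s,t$ this bound is trivial. The space $\cP(D,\nu)$ gives $|X'|\leq s\nu+tD$ in the same way.

Put $\eta=\epsilon/3$. If $D\geq D_\eta$, then Theorem~\ref{thm:ff} gives
$$
\nu D<\frac{p^{1+\eta}}\nu\leq100\,h^{1+11\epsilon/15},
$$
which contradicts \eqref{eq:size}.

If $D<D_\eta$, we apply Proposition~\ref{prop:weil} to $\rho(A)$ and $X$. Since $p\nmid G$, distinct points of $A$ have images that differ in both coordinates. If a subset of $A$ is mapped into a curve of bidegree at most $(1,1)$, then all its four-point determinants vanish under $\pi$. They must then be zero, so the subset lies on a line or a circle. Thus every such curve misses at least $\ell$ points of $\rho(A)$, and $\ell-\log_2p\geq\frac12\log h$ is large. The proposition gives
$$
\nu D\ll_\epsilon\sqrt p\log p\ll\sqrt{\nu h}\,\log h.
$$
Hence $\nu D\ll_\epsilon h(\log h)^2$, which again contradicts \eqref{eq:size}. All constants in the argument are effectively computable.
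\end{proof}

\begin{rem}
Once the set has been placed in $\Z[\sqrt{-u}]$, the proof uses the integrality of the distances only modulo one prime, of size at most $(\log N)^{11/5}$. The exponent $1$ is where the present argument stops. When $D=\nu$, the sieve supplies a prime of size about $\nu\log N$, while Theorem~\ref{thm:ff} gives a contradiction for primes up to about $\nu^3$. A smaller exponent by this route would require a power improvement of the bound $p^{2/3+o(1)}$ for $(\nu,\nu)$-regular cliques.
\end{rem}

\end{document}
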